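# The bottom of the spectrum of non-monotone random Schrödinger operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Schrödinger operators in dimension $d\ge2$ whose potential is a finite range function of i.i.d. variables, with no monotonicity, symmetry or smallness assumption. On $\mathbb Z^d$ we prove a dichotomy for the integrated density of states $N$ at the bottom $E_0$ of the spectrum. Either there is a ground state which is itself a finite range function of the environment, and then $N(E_0+\varepsilon)\asymp\varepsilon^{d/2}$, or $N(E_0+\varepsilon)\le\exp(-c|\log\varepsilon|^d)$. The second bound is attained, so stretched exponential Lifshitz tails can fail. For alloy-type operators on $\mathbb Z^d$ and $\mathbb R^d$ with an arbitrary bounded, compactly supported single-site potential and regular couplings, we prove the same bound and Anderson localization near $E_0$.

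## 1. Introduction

The random Schrödinger operator $-\Delta+V_\omega$ models an electron in a disordered solid. Near the bottom $E_0$ of its spectrum, states are expected to be localized. They are also expected to be so rare that the integrated density of states $N(E_0+\varepsilon)$ vanishes faster than any power of $\varepsilon$. Both facts are classical for the standard models, in which the potential depends monotonically on independent variables [KS86, St01]. Monotonicity tells us which environments have energy close to $E_0$. Without it, neither these environments nor $E_0$ are known. To our knowledge, both questions have remained open even for the alloy-type potential $\sum_z\omega_zu(\cdot-z)$ with a general sign-changing $u$.

In this article we prove the following in all dimensions $d\ge2$: (i) on $\mathbb Z^d$, every finite range potential satisfies $N(E_0+\varepsilon)\le\exp(-c|\log\varepsilon|^d)$, apart from an explicit class for which $N(E_0+\varepsilon)\asymp\varepsilon^{d/2}$; (ii) this bound cannot be improved; (iii) it holds for all nontrivial alloy-type models on $\mathbb Z^d$, and on $\mathbb R^d$ if the couplings take at least three values; (iv) these models are localized near $E_0$ if the couplings have a regular density.

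A related picture appears in the work of Drewitz, Ramírez, Saglietti and Zheng [DRSZ24] on random walk in random environment. Building on Varadhan [V03], they show that the large deviation rate at the origin is realized in rare regions which imitate an optimal environment. That environment lies on the boundary of the convex hull of the support of the one-site law, and it is reached through periodic arrangements and an exponential tilt. Rare regions play a similar role at the spectral edge. An i.i.d. medium imitates every finite pattern, so no environment that we design can have energy below $E_0$. Hence any pattern that can be improved locally costs energy, and a state of energy $E_0+\varepsilon$ needs a region of diameter $c|\log\varepsilon|$ free of it. It is thus enough to find one improvable pattern. Convexity does this for couplings with at least three values. The general case on $\mathbb Z^d$ is a rigidity theorem, proved with tilts and with arrangements of distant defects.

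We now review earlier work without monotonicity. In 1995 Klopp [K95] proved a Wegner estimate for sign-changing $u$, later extended by Hislop and Klopp [HK02]. Lifshitz tails or localization were then obtained at weak disorder [K02, CE12], when the negative part of $u$ is small [Ve02, N06], and on the lattice at strong disorder [Kr12, ESS14]. Closest to our results are those of Klopp and Nakamura [KN09, KN10]. They assume reflection symmetry, which lets Neumann bracketing identify the minimizing environments. They prove Lifshitz tails under this assumption, and they also find examples with $\varepsilon^{d/2}$ behavior. The same symmetry is used for the random displacement model [BLS09, KLNS12].

Section 2 contains the definitions and the main theorem. In Section 3.1 we derive the tail bound from the existence of one non-optimal environment. In Section 3.2 we determine the lattice potentials for which there is none. Section 4 completes the proof.

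## 2. Notation and results

Let $d\ge2$, and let $\mathbb X$ be $\mathbb Z^d$ or $\mathbb R^d$. Put $B_R(x)=\{y\in\mathbb X:|y-x|_\infty<R\}$ and $B_R=B_R(0)$. On $\mathbb Z^d$ we set $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$; integrals are sums, and $\|\nabla f\|^2$ is a sum over edges. A *test function* is a real, compactly supported function, which on $\mathbb R^d$ must belong to $H^1$.

Let $\mu$ be a probability measure whose support is a compact metric space $S$. An *environment* is an element of $\Omega=S^{\mathbb Z^d}$. We equip $\Omega$ with the product topology, the measure $\mathbb P=\mu^{\otimes\mathbb Z^d}$, and the shifts $(\tau_z\omega)_y=\omega_{y+z}$. A family $(V_\omega)_{\omega\in\Omega}$ of bounded real functions on $\mathbb X$ is a *local field* if:

- $V_{\tau_z\omega}=V_\omega(\cdot+z)$ for all $z\in\mathbb Z^d$;
- the map $\omega\mapsto V_\omega|_{B_1}$ is continuous into $L^\infty(B_1)$;
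- for some $r\ge1$, the value $V_\omega(x)$ depends only on the $\omega_z$ with $z\in B_r(x)$.

Given a local field $V$, define
$$H_\omega=-\Delta+V_\omega,\qquad Q_\omega(f)=\|\nabla f\|^2+\int V_\omega f^2,\qquad E_0=\inf_{\omega\in\Omega}\inf\operatorname{spec}H_\omega .$$
Almost every environment has a dense orbit, so $\inf\operatorname{spec}H_\omega=E_0$ almost surely. Let $H^M_\omega$ be the Dirichlet restriction of $H_\omega$ to $B_M$. The *integrated density of states* is
$$N(E)=\lim_{M\to\infty}|B_M|^{-1}\,\mathbb E\operatorname{tr}1_{(-\infty,E]}(H^M_\omega).$$
We are interested in the property that, for some $c>0$,
$$N(E_0+\varepsilon)\le\exp\big(-c|\log\varepsilon|^d\big)\quad\text{for all small }\varepsilon>0. \tag{2.1}$$

We say that $V$ has a *local ground state* if there is a strictly positive local field $\phi$ with $H_\omega\phi_\omega=E_0\phi_\omega$ for all $\omega$. On $\mathbb Z^d$, every strictly positive local field $\phi$ gives such a potential, namely $V=E_0+\Delta\phi/\phi$.

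We say that $V$ is of *alloy type* if $S\subset\mathbb R$ and
$$V_\omega=V_{\rm per}+\sum_{z\in\mathbb Z^d}\omega_z\,u(\cdot-z).$$
Here $V_{\rm per}$ is bounded and $\mathbb Z^d$-periodic, and $u$ is bounded, compactly supported and not almost everywhere zero.

**Theorem 2.1.** *Let $d\ge2$.*

*(i) Let $V$ be a local field on $\mathbb Z^d$. If $V$ has a local ground state, then $N(E_0+\varepsilon)\asymp\varepsilon^{d/2}$ as $\varepsilon\downarrow0$. Otherwise (2.1) holds.*

*(ii) There is a potential $\sum_zv_{\omega_z}(\cdot-z)$ on $\mathbb Z^d$, with $S$ finite and each $v_s$ finitely supported, for which*
$$-\log N(E_0+\varepsilon)\asymp|\log\varepsilon|^d .$$

*(iii) Let $V$ be of alloy type. Then (2.1) holds on $\mathbb Z^d$ if $S$ has at least two points, and on $\mathbb R^d$ if $S$ has at least three points.*

*(iv) Let $V$ be of alloy type on $\mathbb Z^d$ or $\mathbb R^d$, and let $\mu$ have a density of bounded variation. Then there is $\delta>0$ such that, almost surely, the spectrum of $H_\omega$ in $[E_0,E_0+\delta]$ is pure point with exponentially decaying eigenfunctions. Strong dynamical localization also holds in this interval.*

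**Remark 2.2.** A local ground state forces $\inf\operatorname{spec}H_\omega=E_0$ for every $\omega$. So (2.1) holds on $\mathbb Z^d$ as soon as two environments have different ground state energies.

**Remark 2.3.** On $\mathbb R^d$, part (iii) can fail when $S$ has two points [KN09]. In dimension one, $N$ may vanish only logarithmically at the edge [BCGL90, BLS09].

**Remark 2.4.** We do not prove the analogue of (i) on $\mathbb R^d$, although the criterion of Proposition 3.1 holds there for every local field. The example in (ii) has $d$ couplings per site. We do not know whether (2.1) is sharp with one coupling per site. Under reflection symmetry, [KN09, KN10] give stronger, stretched exponential bounds.

## 3. Optimal environments

From now on we subtract a constant from $V$ so that $E_0=0$. Thus
$$Q_\omega\ge0\quad\text{for every }\omega\in\Omega. \tag{3.1}$$
The constants $c,C>0$ may change from line to line.

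We use three standard facts about solutions of $H_\omega\phi=0$. First, by the Allegretto–Piepenbrink theorem and (3.1), every $H_\omega$ has a positive solution $\psi$ on $\mathbb X$. Second, for test functions $g$,
$$Q_\omega(\psi g)=\int\psi^2|\nabla g|^2. \tag{3.2}$$
On $\mathbb Z^d$ the right side means $\sum\psi(x)\psi(y)(g(x)-g(y))^2$, summed over edges. Third, by Harnack's inequality, a nonnegative solution in $B_{R+2}$ satisfies $\phi(x)\le e^{CR}\phi(y)$ for $x,y\in B_R$ and $R\ge1$. On $\mathbb R^d$ it is also locally Hölder continuous. The constants do not depend on $\omega$.

Let $\phi$ be a positive solution for $H_\omega$, let $\omega'$ differ from $\omega$ at finitely many sites, and let $\zeta$ be a test function. Replacing $(\omega,\phi)$ by $(\omega',\phi+\zeta)$ changes the energy by
$$D_{\omega,\phi}(\omega',\zeta)=Q_\omega(\zeta)+\int(V_{\omega'}-V_\omega)(\phi+\zeta)^2 .$$
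We call $(\omega,\phi)$ an *optimal pair* if $\phi$ is a positive solution on all of $\mathbb X$ and $D_{\omega,\phi}(\omega',\zeta)\ge0$ for all such $\omega'$ and $\zeta$. An environment is *optimal* if it belongs to an optimal pair. The definition is modelled on Moser's minimal solutions [M86].

Optimality of a pair is preserved by shifts and by multiplying $\phi$ by a positive constant. By continuity of $V$, it also passes to limits $\omega^n\to\omega$, $\phi_n\to\phi>0$, where the second convergence is locally uniform.

### 3.1. The cost of a non-optimal environment

In this subsection $\mathbb X$ is either $\mathbb Z^d$ or $\mathbb R^d$. Fix $\omega^*\in\Omega$ and $R\in\mathbb N$. Call $z\in4R\mathbb Z^d$ *marked* in $\omega$ if
$$\operatorname{dist}(\omega_{z+y},\omega^*_y)<1/R\quad\text{for all }y\in B_R\cap\mathbb Z^d .$$
For $L\in4R\mathbb N$, partition $\mathbb X$ into the cubes $Lx+[-2R,L-2R)^d$, $x\in\mathbb Z^d$. Let $U_L(\omega)$ be the union of those cubes that contain no marked site.

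**Proposition 3.1.** *Suppose that $\omega^*$ is not optimal. Then there are $R$ and $C$ such that, for all $\omega$, all $L\in4R\mathbb N$ and all test functions $f$,*
$$Q_\omega(f)\ge e^{-CL}\int_{\mathbb X\setminus U_L(\omega)}f^2 . \tag{3.3}$$
*Moreover, (2.1) holds.*

The proof uses a weighted Poincaré inequality.

**Lemma 3.2.** *Let $K_j$ be disjoint cubes of side $L\ge2$, with $B_1(z_j)\subset K_j$. For all $\omega$ and all test functions $f$,*
$$\sum_j\int_{K_j}f^2\le e^{CL}\Big(Q_\omega(f)+\sum_j\int_{B_1(z_j)}f^2\Big).$$
*In particular, $Q_\omega(f)\ge e^{-CR}\|f\|^2$ if $f$ vanishes outside $B_R(z)$ and $R\ge1$.*

*Proof.* Write $f=\psi g$ with $\psi$ as in (3.2). The ordinary Poincaré inequality gives
$$\int_{K_j}g^2\le L^C\Big(\int_{K_j}|\nabla g|^2+\int_{B_1(z_j)}g^2\Big).$$
On $K_j$ the function $\psi$ varies by a factor of at most $e^{CL}$. Multiply by $\psi(z_j)^2$, sum over $j$, and use (3.2). For the last assertion, take one cube containing $B_R(z)$ and a set $B_1(z_1)$ disjoint from $B_R(z)$. ∎

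*Proof of Proposition 3.1.*

*Step 1.* We claim that some $R\ge2r+4$ has the following property. If $0$ is marked in $\omega$ and $\phi$ is a positive solution in $B_R$, then there are $\omega'$, equal to $\omega$ outside $B_{R/2}$, and $\zeta$, supported in $B_{R/2}$, such that
$$D_{\omega,\phi}(\omega',\zeta)\le-\phi(0)^2/R. \tag{3.4}$$

Otherwise there is a counterexample $(\omega^R,\phi_R)$ with $\phi_R(0)=1$ for every large $R$. Then $\omega^R\to\omega^*$. By the Harnack and Hölder estimates, a subsequence of $\phi_R$ converges locally uniformly to a positive solution $\phi$ for $H_{\omega^*}$. Fix $\zeta$, and fix new values at finitely many sites. For large $R$, this change applied to $(\omega^R,\phi_R)$ has $D>-1/R$. Passing to the limit shows that $(\omega^*,\phi)$ is optimal, a contradiction.

*Step 2.* Fix this $R$. Since $Q_\omega(|f|)\le Q_\omega(f)$, we may assume $f\ge0$. Let $Z$ be the finite set of marked sites $z$ for which $B_R(z)$ meets the support of $f$.

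Let $\tilde f$ minimize $Q_\omega$ among the test functions equal to $f$ outside $\bigcup_{z\in Z}B_R(z)$. By Lemma 3.2 the minimizer exists and is unique, so $\tilde f=|\tilde f|\ge0$. In each $B_R(z)$ it is a solution, and hence it is either positive or identically zero there. With $g_z=(f-\tilde f)1_{B_R(z)}$ we have
$$Q_\omega(f)=Q_\omega(\tilde f)+\sum_{z\in Z}Q_\omega(g_z).$$

In each cube where $\tilde f>0$, make the change given by (3.4) for $\phi=\tilde f(z+\cdot)$. These changes do not interact. Let $\omega'$ be the resulting environment and $\zeta$ the sum of the perturbations. Applying (3.1) to $\omega'$ gives
$$0\le Q_{\omega'}(\tilde f+\zeta)\le Q_\omega(\tilde f)-R^{-1}\sum_{z\in Z}\tilde f(z)^2 .$$
Harnack's inequality and Lemma 3.2 now yield
$$\sum_{z\in Z}\int_{B_1(z)}f^2\le C\sum_{z\in Z}\big(\tilde f(z)^2+Q_\omega(g_z)\big)\le CQ_\omega(f).$$
Applying Lemma 3.2 to the cubes of the partition that contain a marked site proves (3.3).

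*Step 3.* The sites of $4R\mathbb Z^d$ are marked independently and with positive probability. Thus $\mathbb P(x\in U_L)\le e^{-cL^d}$.

Let $\gamma=e^{-CL}$ be the constant in (3.3), and let $P=1_{(-\infty,\gamma/2]}(H^M_\omega)$. By (3.3), every unit vector $f$ in the range of $P$ satisfies $\int_{U_L}|f|^2\ge1/2$. Also $P(x,x)\le C$. This is clear on $\mathbb Z^d$, and on $\mathbb R^d$ it follows from $P\le e^{1-H^M_\omega}$ and the Feynman–Kac formula. Hence $\operatorname{tr}P\le C|U_L\cap B_M|$, and
$$N(e^{-CL}/2)\le Ce^{-cL^d}.$$
Taking the largest $L\in4R\mathbb N$ with $e^{-CL}/2\ge\varepsilon$ gives (2.1). ∎

### 3.2. Potentials for which every environment is optimal

In this subsection $\mathbb X=\mathbb Z^d$.

**Proposition 3.3.** *If every environment is optimal, then $V$ has a local ground state.*

We assume for the rest of the subsection that every environment is optimal. Fix a constant environment $\bar\omega$. Its potential is a constant $m$, and $m\ge0$ by (3.1). Put $H_0=-\Delta+m$.

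A *defect* is an environment $a$ equal to $\bar\omega$ outside a finite set. Then $H_a=H_0+W_a$ with $W_a$ finitely supported. Placing translates of several defects far apart gives a defect whose perturbation is the sum of the translated perturbations.

Write $f_z=f(\cdot-z)$ and $e_\eta(x)=e^{\eta\cdot x}$. Then
$$H_0e_\eta=\Lambda(\eta)e_\eta,\qquad\Lambda(\eta)=m-2\sum_{j=1}^d(\cosh\eta_j-1).$$
Put $\hat f(\eta)=\sum_xf(x)e^{\eta\cdot x}$. For finitely supported $f$, this is a real Laurent polynomial in the variables $w_j=e^{\eta_j}$, and $\widehat{H_0f}=\Lambda\hat f$. Note that
$$-w_1\Lambda=w_1^2-Aw_1+1,\qquad A=2d+m-\sum_{j\ge2}(w_j+w_j^{-1}). \tag{3.5}$$

We shall show that every defect has a positive solution which is unperturbed outside a finite set. The reason is that two copies of the defect would otherwise interact, as potential wells do in [KlS79]. Division by $\Lambda$ is a Rellich-type argument, as in [KV06]. The cases $m>0$ and $m=0$ need different proofs.

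**Lemma 3.4.** *Suppose $m>0$. Then there is $\theta$ with $\Lambda(\theta)=0$ such that, for every defect $a$, the operator $H_a$ has a positive solution equal to $e_\theta$ outside a finite set.*

*Proof.*

*Step 0.* The set $\mathcal C=\{\Lambda\ge0\}$ is a symmetric, strictly convex body with $0$ in its interior. Since $d\ge2$, its boundary $\Gamma$ is a connected real-analytic hypersurface. Let $h(x)=\max_{\theta\in\Gamma}\theta\cdot x$, which is a norm.

We use the following maximum principle. Suppose that a Schrödinger operator satisfies $H\ge c>0$, that $f^-\in\ell^2$, and that $Hf\ge0$ on $\{f<0\}$. Then $\langle f^-,Hf^-\rangle\le0$, so $f\ge0$.

Let $G$ denote both $H_0^{-1}$ and its convolution kernel. The maximum principle applied to $G(0)e_{-\theta}-G$, for $\theta\in\Gamma$, gives $0<G\le G(0)e^{-h}$. For finitely supported $\sigma$, define $I_\sigma(z)=\langle\sigma,G\sigma_z\rangle$. Then
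$$\sum_zI_\sigma(z)e^{\eta\cdot z}=\frac{\hat\sigma(\eta)\hat\sigma(-\eta)}{\Lambda(\eta)},\qquad\eta\in\operatorname{int}\mathcal C. \tag{3.6}$$
By the Choquet–Deny theorem [CD60], every positive solution for $H_0$ has the form
$$\phi=\int_\Gamma e_\theta\,d\nu(\theta), \tag{3.7}$$
where $\nu$ is a finite positive measure.

*Step 1.* We show that $\inf\operatorname{spec}H_a>0$ for every defect $a$. Write $W=W_a$. The essential spectrum begins at $m$. So if the claim fails, there is a positive $\psi\in\ell^2$ with $H_a\psi=0$. Then $\psi=-G\sigma$ with $\sigma=W\psi$.

For large $z$, apply (3.1) to the defect with perturbation $W+W_z$ and to the function $\psi+\psi_z$. This gives
$$0\le-2I_\sigma(z)+\sum W\psi_z^2+\sum W_z\psi^2 .$$
Hence $I_\sigma\le Ce^{-2h}$, and the left side of (3.6) is bounded above on $\operatorname{int}\mathcal C$.

On the other hand, $\psi\ge cG$ by the maximum principle. So $-\hat\sigma=\Lambda\hat\psi\ge c$ on $\operatorname{int}\mathcal C$, and the right side of (3.6) tends to $+\infty$ at $\Gamma$. This contradiction proves the claim.

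Now place any number of copies of defects $a_1,\dots,a_k$ at mutual distances at least $n$, and call the result $b$. The IMS localization formula gives
$$H_b\ge\min\big\{m,\ \min_i\inf\operatorname{spec}H_{a_i}\big\}-Cn^{-2}\ge c>0 \tag{3.8}$$
for large $n$, with constants depending only on $a_1,\dots,a_k$.

*Step 2.* For a solution $\phi$ of $H_0\phi=0$, put
$$\phi^a=\phi-H_a^{-1}(W_a\phi).$$
Then $H_a\phi^a=0$ and $\phi^a-\phi=-G(W_a\phi^a)$. Conversely, every solution $\Phi$ for $H_a$ equals $\phi^a$, with $\phi=\Phi+G(W_a\Phi)$. By the maximum principle, $\phi$ is positive if and only if $\phi^a$ is.

For $\theta\in\Gamma$ and $\xi\in\ell^2$, let
$$J_a(\xi)=\langle\xi,H_0\xi\rangle+\sum W_a(e_\theta+\xi)^2 .$$
The minimum $T_a(\theta)$ of $J_a$ is attained at $\chi=e_\theta^a-e_\theta$, and it is continuous in $\theta$. Completing the square gives
$$J_a(\xi)=T_a(\theta)+\langle\rho,H_a^{-1}\rho\rangle,\qquad\rho=H_a(e_\theta+\xi). \tag{3.9}$$
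We also have $D_{a,e^a_\theta}(a',\zeta)=J_{a'}(\chi+\zeta)-J_a(\chi)$.

Thus, if $(a,e^a_\theta)$ is optimal, then $T_a(\theta)\le T_{a'}(\theta)$ for all defects $a'$. Taking for $a'$ a translate of $a$ gives $T_a(\theta)\le e^{2\theta\cdot z}T_a(\theta)$ for all $z\in\mathbb Z^d$. Since $\theta\neq0$,
$$(a,e_\theta^a)\text{ optimal}\quad\Longrightarrow\quad T_a(\theta)=0. \tag{3.10}$$

*Step 3.* We find a single $\theta\in\Gamma$ with $T_a(\theta)=0$ for all defects $a$. By compactness of $\Gamma$, it suffices to treat finitely many defects $a_1,\dots,a_k$. Constants in this step may depend on them.

For large $n$, choose a set $Z$ of lattice points within distance $d$ of the sphere $\{|x|=n^3\}$, at mutual distances at least $n$. Since $d\ge2$, we can choose $Z$ and label its points by $1,\dots,k$ so that every point of the sphere is within distance $Cn$ of a point with each label. Let $b$ be the defect with a copy of $a_i$ at every point with label $i$.

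By assumption there is an optimal pair $(b,\phi^b)$, where $\phi$ is a positive solution for $H_0$. Extend $\phi$ to $\mathbb R^d$ by (3.7). Then $\log\phi$ is convex, and its gradient lies in $\mathcal C$. The maximum of $\phi$ on $\{|x|\le n^3\}$ is attained at a point $x^*$ of the sphere, and the gradient at $x^*$ is radial. Normalize so that $\phi(x^*)=1$.

Choose $z_i\in Z$ with label $i$ and $|z_i-x^*|\le Cn$. The radial component of $z_i-x^*$ is bounded, so convexity gives $\phi(z_i)\ge c$. Along a subsequence, $x^*/n^3$ converges to a unit vector $v$, and each $\phi(z_i+\cdot)$ converges to a positive solution for $H_0$.

This limit is bounded on $\{y\in\mathbb Z^d:y\cdot v<0\}$, because $|z_i+y|\le|z_i|$ for such $y$ once $n$ is large. Its measure in (3.7) is therefore carried by the ray $\mathbb R_+v$. This ray meets $\Gamma$ in a single point $\theta$, so
$$\phi(z_i+\cdot)\to c_ie_\theta,\qquad c_i>0,\quad i=1,\dots,k .$$

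For $z\in Z$, let $a(z)$ be the defect consisting only of the copy at $z$, and put $\chi^z=\phi^{a(z)}-\phi$. Since $\phi\le C$ near $z$, we have $|\chi^z(x)|\le Ce^{-h(x-z)}$. It follows that
$$H_b\Big(\phi+\sum_{z\in Z}\chi^z\Big)=\sum_{z\ne z'}W_{a(z)}\chi^{z'}$$
has $\ell^2$ norm at most $n^Ce^{-cn}$. By (3.8), $\|\phi^b-\phi-\sum_z\chi^z\|\to0$.

Consequently $\phi^b(z_i+\cdot)\to c_ie_\theta^{a_i}$ pointwise, while $\tau_{z_i}b\to a_i$. So every pair $(a_i,e_\theta^{a_i})$ is optimal, and (3.10) gives $T_{a_i}(\theta)=0$.

*Step 4.* Fix this $\theta$ and a defect $a$. Write $W=W_a$, $\sigma=We^a_\theta$ and $\chi=e^a_\theta-e_\theta=-G\sigma$. For large $z$, let $b$ be the defect with perturbation $W+W_z$. Put $t=e^{\theta\cdot z}$ and $\xi=\chi+t\chi_z$. Since
$$\langle\chi,H_0\chi_z\rangle=-\langle\sigma,\chi_z\rangle=-\langle\sigma_z,\chi\rangle=I_\sigma(z),$$
expanding gives
$$J_b(\xi)=(1+t^2)T_a(\theta)-2tI_\sigma(z)+t^2\sum W\chi_z^2+\sum W_z\chi^2 .$$
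Also $H_b(e_\theta+\xi)=tW\chi_z+W_z\chi$. Now $T_a(\theta)=T_b(\theta)=0$, so (3.8) and (3.9) imply
$$|I_\sigma(z)|\le Ce^{|\theta\cdot z|-2h(z)}.$$

Let $\eta\in\Gamma\setminus\{\pm\theta\}$. By strict convexity, both points $(\eta\pm\theta)/2$ lie in $\operatorname{int}\mathcal C$. The series in (3.6) therefore converges uniformly near $\eta$, which forces $\hat\sigma(\eta)\hat\sigma(-\eta)=0$. Since $\Gamma$ is connected, real-analytic and symmetric, $\hat\sigma$ vanishes on all of $\Gamma$.

By (3.5) we can write $\hat\sigma=\Lambda\hat q+r_0+r_1w_1$, where $q$ is finitely supported and $r_0,r_1$ are Laurent polynomials in $w_2,\dots,w_d$. For every small real $(\eta_2,\dots,\eta_d)$, two distinct values of $\eta_1$ give a point of $\Gamma$. Hence $r_0=r_1=0$. Thus $\sigma=H_0q$, and $e_\theta^a=e_\theta-q$ is the required solution. ∎

**Lemma 3.5.** *Suppose $m=0$. Then for every defect $a$, the operator $H_a$ has a positive solution equal to $1$ outside a finite set.*

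*Proof.*

*Step 0.* Let $G$ be the Green function of $-\Delta$ if $d\ge3$, and minus the potential kernel if $d=2$, normalized by $-\Delta G=\delta_0$. By [LL10, Chapter 4],
$$G(x)=c_d|x|^{2-d}+O(|x|^{-d})\quad(d\ge3),\qquad G(x)=-c_2\log|x|+c'+O(|x|^{-2})\quad(d=2),$$
with $c_d>0$. We define $I_\sigma$ as before. We also use the Liouville theorem: a harmonic function on $\mathbb Z^d$ that is bounded below by $-C\log(2+|x|)$ is constant.

For every defect $b$ and every finitely supported $\xi$,
$$J_b(\xi):=\|\nabla\xi\|^2+\sum W_b(1+\xi)^2\ge0. \tag{3.11}$$
Indeed, repeat $b$ and $1+\xi$ periodically with a large period, and restrict the function to $M^d$ periods. Its energy is $M^dJ_b(\xi)+O(M^{d-1})$, which is nonnegative by (3.1).

*Step 1.* Let $(a,\Phi)$ be an optimal pair. Write $W=W_a$, $\sigma=W\Phi$ and $s=\sum\sigma$. By the Liouville theorem, $\Phi=\kappa-G\sigma$ for a constant $\kappa$. We claim that $s=0$ and $\kappa>0$.

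Let $\Psi_R$ be harmonic in $B_R$ and equal to $\Phi$ elsewhere. For $\zeta=\Psi_R-\Phi$ we have $Q_a(\zeta)=\sum W\zeta\Psi_R$, so
$$0\le D_{a,\Phi}(\bar\omega,\zeta)=-\sum\sigma\Psi_R .$$
By the Liouville theorem, $\Psi_R/\Psi_R(0)\to1$ pointwise. Hence $s\le0$.

Suppose $s<0$. Then $\Phi=\kappa+|s|G\,(1+o(1))$ at infinity. Positivity forces $d\ge3$ and $\kappa\ge0$, and $\Phi>\kappa$ outside some cube $B\supset\operatorname{supp}W$. Choose $t>\kappa$ such that $t<\Phi$ on the outer boundary of $B$. Let $\xi=\Phi-t$ in $B$ and $\xi=(\Phi-t)^+$ outside $B$.

This function is finitely supported, and $|\nabla\xi|^2\le\nabla\xi\,\nabla\Phi$ on every edge. Therefore
$$t^2J_a(\xi/t)\le-\sum\sigma(\Phi-t)+\sum W\Phi^2=ts<0,$$
which contradicts (3.11). So $s=0$, and $\Phi\to\kappa$ at infinity.

If $\kappa=0$, then for small $t>0$ the function $\min(\Phi,t)$ is superharmonic, nonconstant and equal to $\Phi$ outside a finite set. Its Laplacian has total mass $s=0$, so it is harmonic. This contradicts the Liouville theorem.

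We may therefore normalize so that $\Phi=1+\chi$, where $\chi=-G\sigma=O(|x|^{1-d})$ and $\nabla\chi=O(|x|^{-d})$.

*Step 2.* For large $z$, let $b$ be the defect with perturbation $W+W_z$. Define $\alpha$ and $\beta$ by
$$\alpha=1+\beta\chi(-z),\qquad\beta=1+\alpha\chi(z).$$
Both tend to $1$ as $|z|\to\infty$. Put $\xi=\alpha\chi+\beta\chi_z$, $g=\chi_z-\chi(-z)$ and $g'=\chi-\chi(z)$. Then
$$1+\xi=\alpha\Phi+\beta g=\beta\Phi_z+\alpha g',\qquad H_b(1+\xi)=\beta Wg+\alpha W_zg' .$$
By the decay of $\chi$, inequality (3.11) extends to this $\xi$. Summing by parts and using $\sum\sigma=0$, we obtain
$$0\le\langle1+\xi,H_b(1+\xi)\rangle=-2\alpha\beta I_\sigma(z)+\beta^2\sum Wg^2+\alpha^2\sum W_zg'^2 .$$
Hence, for large $z$,
$$I_\sigma(z)\le C\sum_{|y|\le C}\big(|\nabla\chi(y+z)|^2+|\nabla\chi(y-z)|^2\big). \tag{3.12}$$

*Step 3.* It remains to prove that $\Lambda$ divides $\hat\sigma$, for then $\chi$ is finitely supported. Suppose that it does not.

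The Laurent polynomial $\Lambda$ is irreducible. Indeed, the discriminant $A^2-4$ of (3.5) is not a square, since for $w_3=\dots=w_d=1$ it has a simple zero at $w_2=3+2\sqrt2$.

Let $\mathfrak m$ be the ideal of real Laurent polynomials that vanish at $\eta=0$. By Krull's intersection theorem, applied in the quotient by $(\Lambda)$, there is a largest $n$ with $\hat\sigma\in(\Lambda)+\mathfrak m^n$. Since $s=0$, we have $n\ge1$.

Subtracting a multiple of $\Lambda$ from $\hat\sigma$ changes $\chi=-G\sigma$ and $I_\sigma$ only on finite sets, so it preserves (3.12). We may thus assume that
$$\hat\sigma(\eta)=P(\eta)+O(|\eta|^{n+1}),$$
where $P$ is a real homogeneous polynomial of degree $n$. Since $\Lambda=-|\eta|^2+O(|\eta|^4)$ and $n$ is maximal, $|\eta|^2$ does not divide $P$.

The Fourier transforms of $\nabla_j\chi$ and of $I_\sigma$ are
$$\frac{(1-e^{-ik_j})\,\hat\sigma(ik)}{\Lambda(ik)}\qquad\text{and}\qquad F(k)=\frac{|\hat\sigma(ik)|^2}{\Lambda(ik)} .$$
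They are smooth on the torus away from $0$. Their derivatives of order $l$ are $O(|k|^{n-1-l})$ and $O(|k|^{2n-2-l})$, respectively. So their weak derivatives are bounded up to order $n-1$ and $2n-2$, respectively.

By Plancherel's theorem, $\sum|z|^{2n-2}|\nabla\chi(z)|^2<\infty$. By (3.12), the positive part of the sequence $|z|^{2n-2}I_\sigma(z)$ is then summable. This sequence consists of the Fourier coefficients of a bounded function, so its Fejér sums at $k=0$ are bounded. By monotone convergence, its negative part is summable too.

It follows that $F\in C^{2n-2}$. By Taylor's theorem, its leading term $P(k)^2/|k|^2$, which is homogeneous of degree $2n-2$, must be a polynomial. Since $d\ge2$, the polynomial $|k|^2$ is irreducible over $\mathbb R$. Hence it divides $P$, a contradiction. ∎

*Proof of Proposition 3.3.* Take $\theta$ from Lemma 3.4 if $m>0$, and $\theta=0$ if $m=0$. Then every defect $a$ has a positive solution $\Phi_a$ equal to $e_\theta$ outside a finite set.

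We first make an observation. If $\chi$ is finitely supported and $H_\omega\chi=0$ outside a cube $K$, possibly empty, then $\chi$ is supported in $K$. Otherwise there are a signed coordinate vector $e$ and a point $x$ maximizing $x\cdot e$ on the support, such that $x+e\notin K$. But then $H_\omega\chi(x+e)=-\chi(x)\ne0$.

Applying this to differences of solutions shows that $\Phi_a$ is unique. It also shows that changing $a$ at a site $z$ changes $\Phi_a$ only in $B_r(z)$. Hence
$$\phi_a(x)=e^{-\theta\cdot x}\Phi_a(x)$$
is shift covariant and depends only on the restriction of $a$ to $B_r(x)$. It is therefore defined for all environments.

If $a$ equals $\bar\omega$ outside $B_r$, then $\Phi_a=e_\theta$ outside $B_{2r}$. By Harnack's inequality and uniqueness, $\Phi_a$ depends continuously on such $a$. Thus $\phi$ is a local field, $c\le\phi\le C$, and $H_\omega(e_\theta\phi_\omega)=0$ for every $\omega$.

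Finally, use (3.2) for both $H_\omega$ and $H_0$. For all $\omega$ and all test functions $g$,
$$Q_\omega(e_\theta\phi_\omega g)\ge c\,\langle e_\theta g,H_0(e_\theta g)\rangle\ge cm\,\|e_\theta\phi_\omega g\|^2 .$$
Since $E_0=0$, this forces $m=0$. So $\theta=0$, and $\phi$ is a local ground state. ∎

## 4. Proof of Theorem 2.1

### 4.1. Part (i) (the dichotomy)

If $V$ has no local ground state, Proposition 3.3 provides a non-optimal environment. Proposition 3.1 then gives (2.1).

If $\phi$ is a local ground state, then $c\le\phi\le C$ by compactness. By (3.2), $Q_\omega(\phi_\omega g)\asymp\|\nabla g\|^2$ and $\|\phi_\omega g\|\asymp\|g\|$. By the min-max principle, each eigenvalue of $H^M_\omega$ is comparable to the corresponding Dirichlet eigenvalue of $-\Delta$ in $B_M$, with uniform constants. Hence $N(\varepsilon)\asymp\varepsilon^{d/2}$. ∎

### 4.2. Part (ii) (sharpness)

The example is a multidimensional version of the operator in [BCGL90]. Its low-lying states are the traps of nestling random walks [Z98, Sz00].

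Let $\mu$ be uniform on $S=\{-1,1\}^d$, and write $\omega_x=(\omega_x^1,\dots,\omega_x^d)$. Let $\mathbf e_1,\dots,\mathbf e_d$ be the coordinate vectors, and put
$$v_s=\sum_{j=1}^d\Big((2^{s^j}-1)1_{\{0\}}+(2^{-s^j}-1)1_{\{\mathbf e_j\}}\Big).$$
For $V_\omega=\sum_zv_{\omega_z}(\cdot-z)$ we have
$$Q_\omega(f)=\sum_x\sum_{j=1}^d\Big(2^{\omega_x^j/2}f(x)-2^{-\omega^j_x/2}f(x+\mathbf e_j)\Big)^2\ge0 .$$

Consider the event that, for all $x\in B_L$ and all $j$, we have $\omega^j_x=-1$ when $x_j\ge0$ and $\omega_x^j=1$ when $x_j<0$. Its probability is at least $e^{-CL^d}$. Take $f(x)=2^{-|x|_1}1_{B_L}(x)$. On this event every edge inside $B_L$ contributes zero to $Q_\omega(f)$, so $Q_\omega(f)\le C4^{-L}\|f\|^2$.

In particular $E_0=0$. Using disjoint, non-adjacent translates of $B_L$ in the min-max principle, we get
$$N(C4^{-L})\ge cL^{-d}e^{-CL^d}.$$
This is the required lower bound on $N$. A constant environment has potential $d/2>0$, so there is no local ground state. The upper bound now follows from part (i). ∎

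### 4.3. Part (iii) (alloy-type potentials)

The next lemma is the counterpart of the fact, proved in [DRSZ24], that the optimum lies on the boundary of the convex hull of the support.

**Lemma 4.1.** *Let $V$ be of alloy type on $\mathbb Z^d$ or $\mathbb R^d$. If $\min S<\omega_0<\max S$, then $\omega$ is not optimal.*

*Proof.* Suppose that $(\omega,\phi)$ is an optimal pair. Let $\omega'$ be obtained by adding $t$ to $\omega_0$, where $\omega_0+t\in S$. Both signs of $t$ are possible, and $D_{\omega,\phi}(\omega',0)=t\int u\phi^2$. Hence $\int u\phi^2=0$. Then, as $\lambda\to0$,
$$0\le D_{\omega,\phi}(\omega',\lambda\zeta)=2t\lambda\int u\phi\zeta+O(\lambda^2).$$
So $\int u\phi\zeta=0$ for all test functions $\zeta$. This gives $u=0$, a contradiction. ∎

If $S$ has at least three points, (2.1) follows from Lemma 4.1 and Proposition 3.1.

Now let $\mathbb X=\mathbb Z^d$, and let $s\ne s'$ be points of $S$. By part (i), it suffices to exclude a local ground state $\phi$. If one exists, it is constant on each constant environment. So all constant environments have potential $0$, and hence $\sum u=0$.

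Let $\omega$ equal $s$ everywhere, except that $\omega_0=s'$. Then $V_\omega=(s'-s)u$, and $\phi=\phi_\omega$ is constant outside a finite set. Therefore
$$0=\sum_xV_\omega(x)=\sum_x\frac{\Delta\phi(x)}{\phi(x)}=\sum_{\text{edges }\{x,y\}}\frac{(\phi(x)-\phi(y))^2}{\phi(x)\phi(y)} .$$
So $\phi$ is constant and $u=0$, a contradiction. ∎

### 4.4. Part (iv) (localization)

We use the bootstrap multiscale analysis of Germinet and Klein [GK01, Section 3]. For alloy-type operators it yields the conclusions of (iv) in a neighborhood of $E_0=0$ under the following two conditions.

**(W)** For all $E$ in an open interval containing $0$, all $\eta\in(0,1]$ and all large $M$,
$$\mathbb P\big(\operatorname{dist}(E,\operatorname{spec}H_\omega^M)\le\eta\big)\le CM^{2d}\eta .$$

**(I)** For some $p>2d$, with probability tending to one as $M\to\infty$,
$$\big\|1_{B_M\setminus B_{M-3}}(H_\omega^M)^{-1}1_{B_{M/3}}\big\|\le M^{-p}.$$

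*Step 1.* We check (I). By Lemma 4.1, inequality (3.3) is available. Take the largest $L\in4R\mathbb N$ with $e^{-CL}\ge M^{-1/2}$. The probability that $U_L$ meets $B_M$ is at most $CM^de^{-c(\log M)^d}$, which tends to zero because $d\ge2$. Outside this event $H_\omega^M\ge M^{-1/2}$. The Combes–Thomas estimate then gives (I) for every $p$.

*Step 2.* By absorbing a multiple of $\sum_zu(\cdot-z)$ into $V_{\rm per}$, we may assume that the convex hull of $S$ is $[-b,b]$. The form $Q_\omega(f)$ is affine in each $\omega_z$, so (3.1) holds for all $\omega\in[-b,b]^{\mathbb Z^d}$.

Apply Lemma 4.1 and Proposition 3.1 to this enlarged set of environments, with $\omega^*\equiv0$. Since $U_L(\omega^*)$ is empty, (3.3) gives $\gamma>0$ such that
$$H_*:=-\Delta+V_{\rm per}\ge2\gamma .$$

*Step 3.* Given this gap, (W) follows by dilating the couplings, as in [K95, HK02]. Let $\lambda_j(\omega)$ be the eigenvalues of $H_\omega^M$ in increasing order. Let $|E|\le\gamma/2$. We may assume $\eta\le\gamma/2$. Put $t=1+3\eta/\gamma$. Since $H_{t\omega}=tH_\omega-(t-1)H_*$, we have
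$$\lambda_j(t\omega)\le t\lambda_j(\omega)-2(t-1)\gamma .$$
Thus $\lambda_j(\omega)\le E+\eta$ implies $\lambda_j(t\omega)\le E-2\eta$. It follows that
$$\mathbb P\big(|\lambda_j(\omega)-E|\le\eta\big)\le\mathbb P\big(\lambda_j(t\omega)<E-\eta\big)-\mathbb P\big(\lambda_j(\omega)<E-\eta\big).$$

The density has compact support and bounded variation. So the laws of $t\omega_0$ and $\omega_0$ are at total variation distance at most $C\eta$. At most $CM^d$ couplings affect $H^M_\omega$, and hence the right side is at most $CM^d\eta$. Only indices $j\le CM^d$ can have $\lambda_j\le\gamma$. Summing over them proves (W), and with it part (iv). ∎
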